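\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Nodd}{N_{\mathrm{odd}}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Simple zeros in short intervals]{Simple zeros of the Riemann zeta-function \\ in intervals shorter than $\sqrt{T}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove unconditionally that, for every $\theta\ge 12/25$ and all large $T$, a positive proportion of the zeros of the Riemann zeta-function with ordinates in $(T,T+T^{\theta}]$ are simple and lie on the critical line. For $\theta=1/2$ the proportion exceeds $2.3\%$. In particular, Selberg's 1942 theorem on critical zeros in short intervals holds for simple zeros throughout its range. Earlier results on simple zeros required $\theta>0.55$. The proof combines (i) a new lower bound for the number of distinct zeros, obtained from Weil's explicit formula by a Cayley transform, with (ii) a count of the sign changes of Hardy's function by Levinson's method with a short mollifier.
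\end{abstract}

\maketitle

\section{Introduction}

\subsection{Critical zeros in short intervals}
Let $\rho=\beta+i\gamma$ denote the non-trivial zeros of the Riemann zeta-function $\zeta(s)$. No unproved hypothesis is used in this paper. Fix $0<\theta<1$ and, for large $T$, put
\[
H=T^{\theta}\qquad\text{and}\qquad L=\log\frac{T}{2\pi}.
\]
Let $N$ be the number of zeros with $T<\gamma\le T+H$, counted with multiplicity, so that $N\sim HL/(2\pi)$. Let $N_s$ be the number of these zeros that are simple and have $\beta=\frac12$. It is conjectured that $N_s=N$.

Selberg \cite{Sel} proved that a positive proportion of the $N$ zeros lie on the critical line whenever $\theta>1/2$, and Karatsuba \cite{Kar} extended this to $\theta>27/82$. Their method detects sign changes of Hardy's function, and so it does not distinguish a simple zero from a zero of order $3,5,7,\dots$. This leaves the question of whether Selberg's theorem is true for simple zeros, that is, whether
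\begin{equation}\label{question}
N_s\gg N\qquad\text{for every fixed }\theta>\tfrac12 .
\end{equation}

Two methods are known to give a positive proportion of simple critical zeros. The first is that of Levinson \cite{Lev}, as Heath-Brown \cite{HB} and Selberg observed. With it, Steuding \cite{St} proved that $N_s\gg N$ for $\theta\ge0.552$. The second is the recent unconditional form of Montgomery's pair correlation argument, which appears in the paper of Alp\"oge and Furman \cite{AF} and was given another proof by Lamzouri \cite{Lam}. Wang \cite{W} has carried this method over to short intervals. There the pair correlation formula leads to the proportion
\begin{equation}\label{MT}
2-M(\theta),\qquad\text{where}\qquad M(\theta):=\frac{\theta}{2}+\frac{1}{\sqrt2}\cot\frac{\theta}{\sqrt2},
\end{equation}
which is positive for $\theta>0.5501\ldots$. To our knowledge, it has not been shown before that $(T,T+\sqrt T\,]$ contains the ordinate of even one simple zero for all large $T$.

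\subsection{Simple zeros below the square root}
We prove \eqref{question}, and we go somewhat beyond the exponent $1/2$. Our bound involves the function
\begin{equation}\label{defE}
E(\theta):=\sum_{m=1}^{\infty}\frac{m!}{(2m+1)!}\,\theta^{2m+1}=\frac{\theta^3}{6}+\frac{\theta^5}{60}+\frac{\theta^7}{840}+\cdots .
\end{equation}

\begin{theorem}\label{main}
Let $\frac13<\theta<1$ and $0<\nu<\frac14(3\theta-1)$. Then, as $T\to\infty$,
\[
N_s\ge\Big(\theta-E(\theta)-\tfrac12\,\mathbf{C}(\nu)+o(1)\Big)N,
\]
where $\mathbf{C}(\nu)$ is the value of the extremal problem \eqref{EP}.
\end{theorem}

Proposition \ref{numerics} shows that $\mathbf{C}(\nu)\le1-\frac57\nu$ for $0<\nu\le\frac16$. This gives the following explicit statement.

\begin{corollary}\label{cor}
Let $\theta<1$ be fixed and let $T$ be sufficiently large. Then
\[
N_s>0.0004\,N\quad\text{if }\ \theta\ge\tfrac{12}{25},\qquad\text{and}\qquad N_s>0.023\,N\quad\text{if }\ \theta\ge\tfrac12 .
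\]
\end{corollary}

We do not reach Karatsuba's exponent. The explicit bound behind Corollary \ref{cor} becomes negative just below $\theta=0.48$, and for shorter intervals the problem remains open.

\subsection{Two auxiliary counts}
Among the zeros with $T<\gamma\le T+H$, let $N_+$ be the number of \emph{distinct} zeros with $\beta\ge\frac12$, and let $\Nodd$ be the number of \emph{distinct} zeros of odd multiplicity with $\beta=\frac12$. Then
\begin{equation}\label{count}
2N_++\Nodd\le N+2N_s .
\end{equation}
Indeed, a simple critical zero contributes $3$ to each side. A critical zero of multiplicity $m\ge2$ contributes $m$ to the right side, and it contributes $2$ or $3$ to the left side according as $m$ is even or odd. A pair $\{\rho,1-\overline\rho\}$ off the critical line contributes $2$ to the left side and at least $2$ to the right side. By \eqref{count}, Theorem \ref{main} follows at once from the next two results.

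\begin{theorem}\label{distinct}
Let $0<\theta<1$. Then $N_+\ge\big(\theta-E(\theta)+o(1)\big)N$ as $T\to\infty$.
\end{theorem}

\begin{theorem}\label{odd}
Let $\frac13<\theta<1$ and $0<\nu<\frac14(3\theta-1)$. Then $\Nodd\ge\big(1-\mathbf{C}(\nu)+o(1)\big)N$ as $T\to\infty$.
\end{theorem}

Theorem \ref{distinct} is proved in Section \ref{sec2}. As in \cite{AF}, we bound $N_+$ from below by the positive index of a finite section of Weil's Hermitian form; see also Bombieri \cite{Bom}. In \cite{AF} the index is estimated through the Hilbert--Schmidt norm. We instead choose test functions on which the form is at least the identity minus a non-negative form of small trace. The device is the Cayley transform, familiar from Schur's work \cite{Sch} on bounded analytic functions. At $\theta=\frac12$ it gives the proportion $0.4786\ldots$, whereas the Cauchy--Schwarz inequality and the constant in \eqref{MT} give $1/M(\frac12)=0.461\ldots$.

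Theorem \ref{odd} is proved in Section \ref{sec3}, by putting together known ideas. It uses Conrey's form \cite{C83,C89} of Levinson's method. The range of the mollifier exponent $\nu$ is the one found by Motohashi \cite{Mot} and Steuding \cite{St}. We include a proof because we need general combinations of derivatives of $\zeta(s)$, and because we must count sign changes and not zeros with multiplicity. The fact that $\mathbf{C}(\nu)<1$ for arbitrarily small $\nu$, which is essential here, was discovered by Conrey, Farmer, Kwan, Lin, and Turnage-Butterbaugh \cite{CFKLT}.

\subsection{Notation}
We write $\widehat F(z)=\int_{\R}F(u)e^{-izu}\dd u$, and $\Lambda^{*m}$ for the $m$-fold Dirichlet convolution of the von Mangoldt function. The trace of a Hermitian form $B$ on $\CC^d$, that is, the sum of its values at the standard basis vectors, is $\tr B$. The number $A$ is arbitrarily large and $\varepsilon>0$ is arbitrarily small. Implied constants may depend on these and on all other quantities that stay fixed as $T\to\infty$.

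\section{The explicit formula and distinct zeros}\label{sec2}

Put $\gamma_\rho=(\rho-\frac12)/i$, so that $\re\gamma_\rho=\gamma$, $|\im\gamma_\rho|<\frac12$, and $\gamma_{1-\overline\rho}=\overline{\gamma_\rho}$. For $F\in C_c^\infty(\R)$ define
\[
(\A F)(u):=\frac1L\sum_{\ell\ge2}\frac{\Lambda(\ell)}{\sqrt \ell}\,F(u-\log \ell).
\]
Weil's explicit formula \cite[\S5.5]{IK}, applied to the autocorrelation of $F$, states that
\begin{equation}\label{weil}
\sum_\rho\widehat F(\gamma_\rho)\overline{\widehat F(\overline{\gamma_\rho})}
=2\re\Big(\widehat F(\tfrac i2)\overline{\widehat F(-\tfrac i2)}\Big)+\frac1{2\pi}\int_{\R}|\widehat F(\tau)|^2\,\Omega(\tau)\dd\tau-2L\re\int_{\R}(\A F)\,\overline F\dd u .
\end{equation}
Here zeros are counted with multiplicity, and
\[
\Omega(\tau)=\re\frac{\Gamma'}{\Gamma}\Big(\frac14+\frac{i\tau}2\Big)-\log\pi=\log\frac{|\tau|}{2\pi}+O\Big(\frac1{|\tau|}\Big)\qquad(|\tau|\ge1).
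\]
The operator $I-\A$ is inverted by the arithmetic function
\[
a(n):=\sum_{m\ge0}a_m(n),\qquad a_m(n):=L^{-m}\Lambda^{*m}(n).
\]
This function is non-negative, $a(1)=1$, and
\begin{equation}\label{rec}
a(n)=\frac1L\sum_{\ell\mid n}\Lambda(\ell)\,a(n/\ell)\qquad(n\ge2).
\end{equation}
Throughout this section we fix $0<\lambda<\theta$ and set $U=\lambda L$ and $X=e^{U}$.

\subsection{An arithmetic mean value}
Sums of the following kind also occur in the study of the zeros of $\xi'(s)$ by Farmer, Gonek, and Lee \cite{FGL}.

\begin{lemma}\label{arith}
We have $a(n)\le(1-\lambda)^{-1}$ for $n\le X$. Moreover, as $T\to\infty$,
\[
\frac1L\sum_{2\le n\le X}\frac{a(n)^2}{n}\log\frac Xn\longrightarrow E(\lambda).
\]
\end{lemma}

\begin{proof}
Since $\sum_{\ell\mid n}\Lambda(\ell)=\log n$, induction gives $\Lambda^{*m}(n)\le(\log n)^m$. Hence $a_m(n)\le\lambda^m$ for $n\le X$, which proves the first claim. The sum in the second claim equals $\sum_{m,l\ge1}S_{m,l}$, where
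\[
S_{m,l}=\frac1L\sum_{n\le X}\frac{a_m(n)a_l(n)}{n}\log\frac Xn .
\]
Fix $\lambda<\lambda_1<1$. For large $T$, Mertens' estimate gives
\[
\sum_{n\le X}\frac{a_l(n)}n\le\bigg(\frac1L\sum_{n\le X}\frac{\Lambda(n)}n\bigg)^{l}\le\lambda_1^{\,l}.
\]
Thus $0\le S_{m,l}\le\lambda_1^{m+l}$, and by dominated convergence we may treat each pair $(m,l)$ separately.

If $n_1\cdots n_l$ is a product of prime powers that is not squarefree, then some $n_j$ is a proper prime power or two of the $n_j$ are the same prime. So the integers $n$ that are not squarefree contribute $O(1/L)$ to $\sum_{n\le X}a_l(n)/n$, and hence to $S_{m,l}$. For squarefree $n$, we have $a_m(n)=m!\,L^{-m}\prod_{p\mid n}\log p$ if $n$ has exactly $m$ prime factors, and $a_m(n)=0$ otherwise. It follows that $S_{m,l}\to0$ for $m\ne l$, and that
\[
S_{m,m}=m!\sum_{p_1\cdots p_m\le X}\bigg(\prod_{j=1}^m\frac{\log^2p_j}{L^2\,p_j}\bigg)\bigg(\lambda-\sum_{j=1}^m\frac{\log p_j}{L}\bigg)+o(1),
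\]
where the sum is over ordered $m$-tuples of primes. By Mertens' estimate, the measure with mass $(\log p)^2/(L^2p)$ at each point $(\log p)/L$ converges weakly to $u\dd u$ on bounded intervals. Therefore
\[
S_{m,m}\longrightarrow m!\int_{\substack{u_1,\dots,u_m\ge0\\u_1+\dots+u_m\le\lambda}}u_1\cdots u_m\,(\lambda-u_1-\dots-u_m)\dd u_1\cdots\mathrm{d}u_m=\frac{m!\,\lambda^{2m+1}}{(2m+1)!}.
\]
Summing over $m$ gives \eqref{defE}.
\end{proof}

\subsection{Proof of Theorem \ref{distinct}}
We divide the argument into four steps.

\medskip
\noindent{\it Step 1: The test functions.}
Put $\Delta=H/L$ and $d=\lfloor(H-2\Delta)U/(2\pi)\rfloor$, so that $d\sim\lambda N$. For $1\le k\le d$ let
\[
t_k=T+\Delta+\frac{2\pi k}{U},\qquad e_k(u)=U^{-1/2}e^{it_ku}.
\]
The points $t_k$ lie in $[T+\Delta,T+H-\Delta]$, and the functions $e_k$ are orthonormal in $L^2[0,U]$. Fix a smooth $\varphi:\R\to[0,1]$ that equals $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$. Define
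\[
f_k(u):=e_k(u)\,\varphi(U-u)\sum_{n\ge1}\frac{a(n)}{n^{1/2+it_k}}\,\varphi(u-\log n).
\]
Each $f_k$ is smooth and supported in $[0,U]$, and only $n\le X$ contribute to it. By the first claim of Lemma \ref{arith} and repeated integration by parts,
\begin{equation}\label{decay}
\widehat{f_k}(z)\ll T\,\big(1+|\re z-t_k|\big)^{-A}\qquad\big(|\im z|\le\tfrac12\big).
\end{equation}
Directly from the definitions,
\begin{equation}\label{Af}
(\A f_k)(u)=e_k(u)\sum_{n\ge2}\frac{a(n;u)}{n^{1/2+it_k}}\,\varphi(u-\log n),\qquad a(n;u):=\frac1L\sum_{\ell\mid n}\Lambda(\ell)\,a(n/\ell)\,\varphi(U-u+\log\ell).
\end{equation}
By \eqref{rec} we have $0\le a(n;u)\le a(n)$, with $a(n;u)=a(n)$ when $u\le U-1$. Hence
\begin{equation}\label{invert}
f_k-\A f_k=e_k\qquad\text{on }[1,U-1].
\end{equation}

\medskip
\noindent{\it Step 2: The sum over primes.}
For $x\in\CC^d$ put $F=\sum_kx_kf_k$. Since $F$ is supported in $[0,U]$,
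\[
\int_{\R}|F|^2\dd u-2\re\int_{\R}(\A F)\,\overline F\dd u=\int_0^U|F-\A F|^2\dd u-\int_0^U|\A F|^2\dd u .
\]
Restrict the first integral on the right to $[1,U-1]$, and use \eqref{invert} and orthonormality. We get
\begin{equation}\label{cayley}
\int_{\R}|F|^2\dd u-2\re\int_{\R}(\A F)\,\overline F\dd u\ \ge\ \|x\|^2-B_1(x)-B_2(x),
\end{equation}
with the non-negative Hermitian forms
\[
B_1(x)=\int_0^U|\A F|^2\dd u,\qquad B_2(x)=\int_{[0,1]\cup[U-1,U]}\Big|\sum_kx_ke_k\Big|^2\dd u .
\]
Clearly $\tr B_2=2d/U=o(N)$.

The numbers $(\log n)/U$ with $2\le n\le X$ are at least $1/(XU)$ apart modulo $1$. So the dual form of the large sieve inequality \cite[Theorem 7.7]{IK} gives, for arbitrary complex numbers $z_n$,
\[
\sum_{k=1}^d\Big|\sum_{2\le n\le X}z_nn^{-it_k}\Big|^2\le(d+XU)\sum_{2\le n\le X}|z_n|^2 .
\]
Since $\lambda<\theta$, we have $(d+XU)/U\sim H/(2\pi)$. We apply the inequality to \eqref{Af} for each $u\in[0,U]$ and integrate. By Lemma \ref{arith},
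\begin{equation}\label{trB1}
\tr B_1\le\frac{d+XU}{U}\sum_{2\le n\le X}\frac{a(n)^2}{n}\log\frac Xn=\big(E(\lambda)+o(1)\big)N .
\end{equation}
The same argument, with the term $n=1$ treated separately, shows that
\begin{equation}\label{normf}
\sum_{k=1}^d\int_{\R}|f_k|^2\dd u\ll N .
\end{equation}

\medskip
\noindent{\it Step 3: The remaining terms.}
Define
\[
W(x):=\sum_{T<\gamma\le T+H}\widehat F(\gamma_\rho)\overline{\widehat F(\overline{\gamma_\rho})},
\]
and define a third non-negative Hermitian form by
\[
L\,B_3(x):=|\widehat F(\tfrac i2)|^2+|\widehat F(-\tfrac i2)|^2+\sum_{\gamma\notin(T,T+H]}|\widehat F(\gamma_\rho)|^2+\frac1{2\pi}\int_{\R}|\widehat F(\tau)|^2\,|\Omega(\tau)-L|\dd\tau .
\]
In \eqref{weil} we use Plancherel's theorem, the inequality $2|zw|\le|z|^2+|w|^2$, and the symmetry $\rho\mapsto1-\overline\rho$. Together with \eqref{cayley}, this gives
\begin{equation}\label{lower}
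L^{-1}W(x)\ge\|x\|^2-B(x),\qquad B:=B_1+B_2+B_3 .
\end{equation}
Every real number outside $(T,T+H]$ is at distance at least $\Delta$ from every $t_k$, and there are $O(\log(2+|\tau|))$ zeros with $|\gamma-\tau|\le1$. So by \eqref{decay} the first three terms of $B_3$, and the part of the integral outside $(T,T+H]$, contribute $O(1)$ to its trace. For $\tau\in(T,T+H]$ we have $\Omega(\tau)-L\ll H/T$. By \eqref{normf} it follows that $\tr B_3\ll1+NH/T=o(N)$.

\medskip
\noindent{\it Step 4: Counting dimensions.}
The form $B$ is non-negative, so at most $\tr B$ of its eigenvalues are $\ge1$. By \eqref{lower}, $W$ is therefore positive definite on a subspace of dimension at least $d-\tr B$.

On the other hand, consider the subspace of those $x$ for which $\widehat F(\gamma_\rho)=0$ at every zero with $T<\gamma\le T+H$ and $\beta\ge\frac12$. It has codimension at most $N_+$. The form $W$ vanishes on it, because one of $\rho$ and $1-\overline\rho$ always has real part at least $\frac12$. The two subspaces meet only at $0$. Hence, by \eqref{trB1} and the bounds for $\tr B_2$ and $\tr B_3$,
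\[
N_+\ge d-\tr B\ge\big(\lambda-E(\lambda)+o(1)\big)N .
\]
Letting $\lambda\to\theta$ completes the proof. \qed

\medskip
\noindent{\sc Remark.} The Dirichlet series $\sum_{n\ge2}a(n)n^{-s}$ is $-\zeta'(s)/(L\zeta(s)+\zeta'(s))$. Up to sign, this is the Cayley transform $(h-1)/(h+1)$ of $h=1+2\zeta'/(L\zeta)$. Its denominator is $L$ times Levinson's function $\zeta+\zeta'/L$.

\section{Zeros of odd order}\label{sec3}

Call a triple $(P,Q,R)$ \emph{admissible} if $R>0$ and $P,Q$ are real polynomials such that $P(0)=0$, $P(1)=1$, $Q(0)=1$, and $Q(v)+Q(1-v)$ is a non-zero constant. Put
\[
p_0=\int_0^1P(u)^2\dd u,\qquad p_1=\int_0^1P'(u)^2\dd u,\qquad q(v)=e^{Rv}Q(v),
\]
and
\begin{equation}\label{defc}
c_\nu(P,Q,R):=\frac{q(0)^2+q(1)^2}{2}+\int_0^1\Big(\frac{p_1}{\nu}\,q(v)^2+\nu\,p_0\,q'(v)^2\Big)\dd v .
\end{equation}
This is the usual constant of Levinson's method \cite{C89}.

\subsubsection*{Extremal Problem} For $\nu>0$, determine
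\begin{equation}\label{EP}
\mathbf{C}(\nu):=\inf_{(P,Q,R)\ \mathrm{admissible}}\ \frac{\log c_\nu(P,Q,R)}{R}.
\end{equation}

In this section $\theta$ and $\nu$ are as in Theorem \ref{odd}, and $(P,Q,R)$ is a fixed admissible triple. We set $y=e^{\nu L}$ and
\[
\mathcal M(s)=\sum_{h\le y}\frac{b(h)}{h^s},\qquad b(h)=\mu(h)\,P\Big(\frac{\log(y/h)}{\log y}\Big).
\]

\subsection{The mollified second moment in short intervals}
We quote two standard results. In both, $\alpha_1,\alpha_2\ll1/L$ are complex shifts with $|\alpha_1+\alpha_2|\gg1/L$.

The first is the approximate functional equation, in the form given by Young \cite{Y}; see also \cite[Theorem 5.3]{IK}. Let
\[
\Gamma_{\alpha_1,\alpha_2}(s,t)=\pi^{-s-(\alpha_1+\alpha_2)/2}\,\Gamma\Big(\frac{\frac12+\alpha_1+s+it}{2}\Big)\Gamma\Big(\frac{\frac12+\alpha_2+s-it}{2}\Big),
\]
\[
V_{\alpha_1,\alpha_2}(x,t)=\frac1{2\pi i}\int_{(1)}e^{s^2}\Big(1-\frac{4s^2}{(\alpha_1+\alpha_2)^2}\Big)\frac{\Gamma_{\alpha_1,\alpha_2}(s,t)}{\Gamma_{\alpha_1,\alpha_2}(0,t)}\,x^{-s}\,\frac{\mathrm{d}s}{s},
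\]
and $\mathcal X(t)=\Gamma_{-\alpha_2,-\alpha_1}(0,t)/\Gamma_{\alpha_1,\alpha_2}(0,t)$. Then, for $t\asymp T$,
\begin{equation}\label{afe}
\begin{split}
&\zeta(\tfrac12+\alpha_1+it)\,\zeta(\tfrac12+\alpha_2-it)\\
&\qquad=\sum_{m,n\ge1}\Big(\frac mn\Big)^{-it}\bigg(\frac{V_{\alpha_1,\alpha_2}(mn,t)}{m^{1/2+\alpha_1}n^{1/2+\alpha_2}}+\mathcal X(t)\,\frac{V_{-\alpha_2,-\alpha_1}(mn,t)}{m^{1/2-\alpha_2}n^{1/2-\alpha_1}}\bigg)+O(T^{-A}).
\end{split}
\end{equation}
By Stirling's formula, $\mathcal X(t)=(t/2\pi)^{-\alpha_1-\alpha_2}(1+O(1/T))$ and $\mathcal X^{(j)}(t)\ll T^{-j}$. Likewise, for $x\ge1$,
\begin{equation}\label{Vbound}
x^it^j\,\partial_x^i\partial_t^j\,V_{\alpha_1,\alpha_2}(x,t)\ll T^{\varepsilon}(1+x/T)^{-A}.
\end{equation}

The second is the evaluation of the main term of the mollified moment, due to Conrey \cite{C83,C89}; see also \cite{Y}. Uniformly in the shifts,
\begin{equation}\label{conrey}
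\begin{split}
\Sigma(\alpha_1,\alpha_2)&:=\sum_{h,k\le y}\frac{b(h)b(k)\,(h,k)^{1+\alpha_1+\alpha_2}}{h^{1+\alpha_2}k^{1+\alpha_1}}\\
&=\frac1{\log y}\bigg(\int_0^1\big(P'(u)+\alpha_1P(u)\log y\big)\big(P'(u)+\alpha_2P(u)\log y\big)\dd u+o(1)\bigg).
\end{split}
\end{equation}

\begin{lemma}\label{moment}
Let $\Phi\in C_c^\infty(\R)$ and $\phi(t)=\Phi((t-T)/H)$. Put $\alpha_j=z_j/L$ for $j=1,2$. Then, uniformly for complex $z_1,z_2$ with $|z_j+R|\le R/2$,
\begin{equation*}
\begin{split}
&\int_{\R}\zeta(\tfrac12+\alpha_1+it)\,\zeta(\tfrac12+\alpha_2-it)\,|\mathcal M(\tfrac12+it)|^2\,\phi(t)\dd t\\
&\qquad=\bigg(\frac{1+e^{-z_1-z_2}}{2}+\Big(\frac{p_1}{\nu}+\nu\,p_0\,z_1z_2\Big)\int_0^1e^{-(z_1+z_2)v}\dd v\bigg)\int_{\R}\phi(t)\dd t+o(H).
\end{split}
\end{equation*}
\end{lemma}

\begin{proof}
Let $h,k\le y$ be coprime. We multiply \eqref{afe} by $(h/k)^{-it}\phi(t)$ and integrate. We give the details for the first of the two sums in \eqref{afe}. The second is treated in the same way, with $\mathcal X(t)$ absorbed into the weight.

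\medskip
\noindent{\it Step 1: The diagonal.}
The terms with $hm=kn$ are those with $m=k\ell$ and $n=h\ell$. We insert the definition of $V_{\alpha_1,\alpha_2}$, sum over $\ell$ to obtain $\zeta(1+\alpha_1+\alpha_2+2s)$, and move the line of integration to $\re s=-\frac14$. The pole of the zeta-function is cancelled by the polynomial factor. So these terms contribute
\begin{equation}\label{diag}
\frac{\zeta(1+\alpha_1+\alpha_2)}{h^{1/2+\alpha_2}k^{1/2+\alpha_1}}\int_{\R}\phi(t)\dd t+O\big(HT^{\varepsilon}(hkT)^{-1/4}\big).
\end{equation}

\medskip
\noindent{\it Step 2: The off-diagonal terms.}
Write $x=kn$ and $r=hm-kn\ne0$, so that the oscillating factor is $(1+r/x)^{-it}$. By \eqref{Vbound} and repeated integration by parts in $t$, the terms with $|r|>xT^\varepsilon/H$ contribute $O(T^{-A})$. Among the others, \eqref{Vbound} lets us discard those with $x^2>hkT^{1+\varepsilon}$.

We estimate what remains for each fixed $t$ and $r$. The variable $x$ runs over one residue class modulo $hk$, say $x=x_0+hkj$, inside an interval. We cut this interval into pieces contained in dyadic ranges $[Y,2Y)$, with $Y^2\le hkT^{1+\varepsilon}$. Note that $Y\le T$, since $\nu<\frac12$. On such a piece,
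\[
\Big|\frac{\mathrm{d}^2}{\mathrm{d}j^2}\,t\log\Big(1+\frac rx\Big)\Big|\asymp\frac{T|r|(hk)^2}{Y^3}.
\]
By van der Corput's second derivative test \cite[Theorem 5.9]{T}, the sum of $(1+r/x)^{-it}$ over any subinterval of the piece is
\[
\ll\Big(\frac{T|r|}{Y}\Big)^{1/2}+\frac{Y^{3/2}}{hk\,(T|r|)^{1/2}}+1\ll T^{\varepsilon}\Big(\frac{T|r|}{Y}\Big)^{1/2}.
\]
By \eqref{Vbound}, the weight $m^{-1/2-\alpha_1}n^{-1/2-\alpha_2}V_{\alpha_1,\alpha_2}(mn,t)$ has supremum and total variation $O(T^\varepsilon\sqrt{hk}/Y)$ on the piece. We use partial summation and then sum over $0<|r|\le2YT^\varepsilon/H$. Each dyadic range contributes
\[
\ll T^{O(\varepsilon)}\,\frac{\sqrt{hk}}{Y}\Big(\frac TY\Big)^{1/2}\Big(\frac YH\Big)^{3/2}=T^{O(\varepsilon)}\,\frac{(hkT)^{1/2}}{H^{3/2}} .
\]
After summing over $Y$ and integrating over $t$, the off-diagonal terms are
\begin{equation}\label{offdiag}
\ll T^{O(\varepsilon)}(hkT/H)^{1/2}.
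\end{equation}

\medskip
\noindent{\it Step 3: Summing over the mollifier.}
We have
\[
|\mathcal M(\tfrac12+it)|^2=\sum_{g\le y}\frac1g\sum_{\substack{h,k\le y/g\\(h,k)=1}}\frac{b(gh)b(gk)}{\sqrt{hk}}\Big(\frac hk\Big)^{-it}.
\]
The errors in \eqref{diag} and \eqref{offdiag} therefore contribute
\[
\ll T^{O(\varepsilon)}\big(Hy^{1/2}T^{-1/4}+y^2\,T^{1/2}H^{-1/2}\big).
\]
This is $o(H)$, because $\nu<\frac14(3\theta-1)<\frac12$. On the support of $\phi$ we have $\mathcal X(t)=e^{-z_1-z_2}+O(H/T)$. So the main terms add up to $\int\phi$ times
\[
\zeta(1+\alpha_1+\alpha_2)\,\Sigma(\alpha_1,\alpha_2)+\big(e^{-z_1-z_2}+o(1)\big)\,\zeta(1-\alpha_1-\alpha_2)\,\Sigma(-\alpha_2,-\alpha_1).
\]
Since $\int_0^1PP'=\frac12$, formula \eqref{conrey} reads
\[
\nu L\,\Sigma(\alpha_1,\alpha_2)=p_1+\tfrac12\nu(z_1+z_2)+\nu^2p_0z_1z_2+o(1).
\]
The lemma follows on using $\zeta(1+s)=1/s+O(1)$.
\end{proof}

\subsection{Proof of Theorem \ref{odd}}
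Write the functional equation as $\zeta(s)=\chi(s)\zeta(1-s)$. In the upper half-plane let $Z(s)=\chi(s)^{-1/2}\zeta(s)$, which is holomorphic there and real on the critical line. Thus $\Nodd$ counts the sign changes of $Z(\frac12+it)$.

\medskip
\noindent{\it Step 1: The auxiliary function.}
With $D=\mathrm{d}/\mathrm{d}s$, define
\[
K(s)=Q\Big(\frac12-\frac DL\Big)Z(s),\qquad G(s)=\chi(s)^{1/2}K(s).
\]
The polynomial $Q(\frac12-v)-Q(\frac12)$ is odd, and derivatives of $Z$ of odd order are purely imaginary on the critical line. Hence
\begin{equation}\label{realpart}
\re K(\tfrac12+it)=Q(\tfrac12)\,Z(\tfrac12+it),\qquad Q(\tfrac12)\ne0 .
\end{equation}
For bounded $\re s$ and $\im s=T+O(H)$, Stirling's formula gives $-\chi'/\chi(s)=L+O(H/T)$, and shows that the derivatives of $\chi'/\chi$ are $O(1/T)$. In this region, therefore,
\begin{equation}\label{Gapprox}
G(s)=Q\Big(-\frac DL\Big)\zeta(s)+O\bigg(\frac HT\sum_{j\le\deg Q}|\zeta^{(j)}(s)|\bigg).
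\end{equation}
Put $\sigma_0=\frac12-R/L$ and $\psi(s)=\mathcal M(s+R/L)$. Both $Q(-D/L)\zeta$ and $\psi$ are Dirichlet series with constant term $1$. Fix $\sigma_1\ge3$ so large that, on $\re s=\sigma_1$, the absolute values of the remaining terms of each series add up to at most $\frac14$.

Moving the endpoints $T$ and $T+H$ by at most $1$ changes $N$ and $\Nodd$ by $O(L)$. So we may assume that $G\psi$ has no zeros on the horizontal sides of the rectangle $[\sigma_0,\sigma_1]\times[T,T+H]$. By the usual application of Jensen's formula \cite[\S9.4]{T}, the arguments of $G$ and of $G\psi$ are $O(L)$ on those sides.

\medskip
\noindent{\it Step 2: Sign changes.}
Counting with multiplicity in this rectangle, let $G$ have $n_0$ zeros on the critical line and $n_1$ zeros to its right. Write $K(\frac12+it)=\Pi(t)K_0(t)$, where $\Pi$ is a real polynomial of degree $n_0$ and $K_0$ does not vanish on $[T,T+H]$.

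The argument of $\chi(\frac12+it)^{-1/2}$ increases by $\pi N+O(L)$ on this interval. Apply the argument principle to $G$ in $[\frac12,\sigma_1]\times[T,T+H]$, with small indentations at the zeros on the left side. It shows that the argument of $K_0$ increases by
\[
\pi\,(N-2n_1-n_0)+O(L).
\]
So $\re K_0$ changes sign at least $N-2n_1-n_0-O(L)$ times. By \eqref{realpart}, each of these sign changes that is not at a root of $\Pi$ is a sign change of $Z(\frac12+it)$. Hence
\begin{equation}\label{signs}
\Nodd\ge N-2(n_0+n_1)-O(L).
\end{equation}

\medskip
\noindent{\it Step 3: Littlewood's lemma.}
Apply $Q(-\partial_{z_1})Q(-\partial_{z_2})$ to the formula of Lemma \ref{moment} at $z_1=z_2=-R$, using Cauchy's integral formula for the error term. The operator $Q(-\partial_z)$, at $z=-R$, sends $e^{-zv}$ to $q(v)$ and $ze^{-zv}$ to $-q'(v)$. So the main term becomes $c_\nu(P,Q,R)\int\phi$. In the same way, the mean square of $\zeta^{(j)}\psi$ on $\re s=\sigma_0$ is $O(L^{2j})$, so that the error in \eqref{Gapprox} is negligible. We choose $\Phi$ to majorize the characteristic function of $[0,1]$, with integral arbitrarily close to $1$. This gives
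\[
\frac1H\int_T^{T+H}|G\psi(\sigma_0+it)|^2\dd t\le c_\nu(P,Q,R)+o(1).
\]
On $\re s=\sigma_1$, the function $\log(G\psi)$ is within $O(H/T)$ of a Dirichlet series that has no constant term and converges absolutely, uniformly in $T$. Its integral over $[T,T+H]$ is thus $O(1+H^2/T)=o(H)$. Littlewood's lemma \cite[\S9.9]{T} and the concavity of the logarithm now give
\[
\frac{2\pi R}{L}\,(n_0+n_1)\le\int_T^{T+H}\log|G\psi(\sigma_0+it)|\dd t+o(H)\le\frac H2\log c_\nu(P,Q,R)+o(H).
\]
Inserting this in \eqref{signs}, we obtain $\Nodd\ge\big(1-R^{-1}\log c_\nu(P,Q,R)+o(1)\big)N$. As the admissible triple was arbitrary, this proves Theorem \ref{odd}, and with it Theorem \ref{main}. \qed

\section{Numerical bounds}\label{sec4}

In \cite{CFKLT} the function $Q$ is chosen by solving an Euler--Lagrange equation. For our purposes a logistic function is good enough, and it allows every integral to be evaluated in closed form.

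\begin{proposition}\label{numerics}
For $0<\nu\le\frac16$ we have $\mathbf{C}(\nu)\le1-\frac57\,\nu$.
\end{proposition}

\begin{proof}
Take
\[
R=\frac1\nu,\qquad P(u)=\frac{5u+u^2}{6},\qquad Q_0(v)=\frac{1}{1+e^{3(v-1/2)/\nu}},\qquad Q=\frac{Q_0}{Q_0(0)} .
\]
Then $p_0=331/1080$ and $p_1=109/108$. The function $Q_0(\frac12+v)-\frac12$ is odd. Approximating it by odd polynomials, we see that $Q$ is a limit in $C^1[0,1]$ of polynomials that form admissible triples with $P$ and $R$. Since \eqref{defc} is continuous in that norm, we have $\mathbf{C}(\nu)\le\nu\log c_\nu(P,Q,R)$.

Put $w(x)=e^x/(1+e^{3x})$ and $x_0=1/(2\nu)$. The substitution $v=\frac12+\nu x$ in \eqref{defc} gives
\[
Q_0(0)^2\,e^{-R}\,c_\nu(P,Q,R)=\frac{w(-x_0)^2+w(x_0)^2}{2}+\int_{-x_0}^{x_0}\big(p_1w^2+p_0w'^2\big)\dd x .
\]
Since $p_0p_1\ge\frac14$, we have $p_1w^2+p_0w'^2\ge|ww'|$. So the boundary terms are at most the integral of $p_1w^2+p_0w'^2$ over $|x|>x_0$. The right side is therefore at most
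\[
J:=\int_{\R}\big(p_1w^2+p_0w'^2\big)\dd x .
\]
Let $\kappa=\Gamma(\frac13)\Gamma(\frac23)=2\pi/\sqrt3$. With $s=e^{3x}$, Euler's beta integral gives
\begin{align*}
\int_{\R}w^2\dd x&=\frac13\int_0^\infty\frac{s^{-1/3}}{(1+s)^2}\dd s=\frac{\kappa}{9},\\
\int_{\R}w'^2\dd x&=\frac13\int_0^\infty\frac{s^{-1/3}(1-2s)^2}{(1+s)^4}\dd s=\frac{\kappa}{18}\cdot\frac{28-32+40}{27}=\frac{2\kappa}{27}.
\end{align*}
Hence $J=\frac{983}{7290}\,\kappa=0.48915\ldots$, and $\log J<-0.715$. For $\nu\le\frac16$ we also have
\[
-2\log Q_0(0)\le2\log(1+e^{-9})<0.0003 .
\]
It follows that $\mathbf{C}(\nu)\le1-0.7147\,\nu\le1-\frac57\,\nu$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
On $[0,1]$ we have $E'(\theta)\le\sum_{m\ge1}m!/(2m)!<1$, so $\theta-E(\theta)$ is increasing. Let $\frac13<\theta_0\le\frac59$ and $\theta_0\le\theta<1$. We apply Theorem \ref{main} and Proposition \ref{numerics}, and let $\nu$ increase to $\frac14(3\theta_0-1)$. This gives
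\[
\liminf_{T\to\infty}\frac{N_s}{N}\ge\theta_0-\frac12-E(\theta_0)+\frac{5}{56}\,(3\theta_0-1).
\]
From \eqref{defE} we have $E(\frac{12}{25})<0.01887$ and $E(\frac12)<0.02137$. For $\theta_0=\frac{12}{25}$ the right side therefore exceeds
\[
-0.02-0.01887+0.03928=0.00041,
\]
and for $\theta_0=\frac12$ it exceeds $-0.02137+0.04464=0.02327$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AF} L. Alp\"oge and R. Furman, \emph{More than two thirds of the zeta zeros are simple and on the critical line}, preprint (2026), arXiv:2608.13637.

\bibitem{Bom} E. Bombieri, \emph{Remarks on Weil's quadratic functional in the theory of prime numbers, I}, Atti Accad. Naz. Lincei Rend. Lincei Mat. Appl. 11 (2000), 183--233.

\bibitem{C83} J. B. Conrey, \emph{Zeros of derivatives of Riemann's $\xi$-function on the critical line}, J. Number Theory 16 (1983), 49--74.

\bibitem{C89} J. B. Conrey, \emph{More than two fifths of the zeros of the Riemann zeta function are on the critical line}, J. Reine Angew. Math. 399 (1989), 1--26.

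\bibitem{CFKLT} J. B. Conrey, D. W. Farmer, C.-H. Kwan, Y. Lin, and C. L. Turnage-Butterbaugh, \emph{Short mollifiers of the Riemann zeta-function}, preprint (2025).

\bibitem{FGL} D. W. Farmer, S. M. Gonek, and Y. Lee, \emph{Pair correlation of the zeros of the derivative of the Riemann $\xi$-function}, J. Lond. Math. Soc. (2) 90 (2014), 241--269.

\bibitem{HB} D. R. Heath-Brown, \emph{Simple zeros of the Riemann zeta-function on the critical line}, Bull. London Math. Soc. 11 (1979), 17--18.

\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic Number Theory}, Amer. Math. Soc. Colloq. Publ. 53, Providence, RI, 2004.

\bibitem{Kar} A. A. Karatsuba, \emph{On the zeros of the function $\zeta(s)$ on short intervals of the critical line}, Izv. Akad. Nauk SSSR Ser. Mat. 48 (1984), 569--584.

\bibitem{Lam} Y. Lamzouri, \emph{A new proof that more than $2/3$ of the zeros of the Riemann zeta function are simple and on the critical line}, preprint (2026), arXiv:2609.02882.

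\bibitem{Lev} N. Levinson, \emph{More than one third of zeros of Riemann's zeta-function are on $\sigma=1/2$}, Adv. Math. 13 (1974), 383--436.

\bibitem{Mot} Y. Motohashi, \emph{A note on the mean value of the zeta and $L$-functions, V}, Proc. Japan Acad. Ser. A Math. Sci. 62 (1986), 399--401.

\bibitem{Sch} I. Schur, \emph{\"Uber Potenzreihen, die im Innern des Einheitskreises beschr\"ankt sind}, J. Reine Angew. Math. 147 (1917), 205--232.

\bibitem{Sel} A. Selberg, \emph{On the zeros of Riemann's zeta-function}, Skr. Norske Vid.-Akad. Oslo I (1942), no. 10, 1--59.

\bibitem{St} J. Steuding, \emph{On simple zeros of the Riemann zeta-function in short intervals on the critical line}, Acta Math. Hungar. 96 (2002), 259--308.

\bibitem{T} E. C. Titchmarsh, \emph{The Theory of the Riemann Zeta-Function}, 2nd ed., revised by D. R. Heath-Brown, Oxford University Press, 1986.

\bibitem{W} B. Wang, \emph{Simple critical zeros and distinct zeros of the Riemann zeta function in short intervals}, preprint (2026), arXiv:2609.07918.

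\bibitem{Y} M. P. Young, \emph{A short proof of Levinson's theorem}, Arch. Math. (Basel) 95 (2010), 539--548.

\end{thebibliography}

\end{document}
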